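# Deterministic $(2+\varepsilon)\Delta$-edge-coloring by halving outdegrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ghaffari and Su proved that a $(2+\varepsilon)\Delta$-edge-coloring can be computed deterministically in $O(\varepsilon^{-3}\log^{11}n)$ rounds of the LOCAL model. We give a short proof that uses no other distributed algorithm. Vertices color their incoming edges greedily, using candidate colors from a fixed table. An edge that stays uncolored is directed away from an endpoint that has used at least half of its candidates. One union bound over stars shows that, for a suitable table, this halves the bound on the outdegree. The algorithm takes $O(\varepsilon^{-2}\log n)$ rounds, or $O(\varepsilon^{-2}\log\Delta+\log^*n)$ when preceded by Linial's color reduction.

## 1. Introduction

We use the standard LOCAL model. The network is a simple graph with $n$ vertices and maximum degree $\Delta$. Vertices have distinct identifiers in $[N]=\{1,\dots,N\}$, where $N=n^{O(1)}$, and they know $N$ and $\Delta$. In each round, every vertex exchanges messages with its neighbors. Message size and local computation are unrestricted. Throughout, $0<\varepsilon\le1$ and $\Delta\ge2$ (for $\Delta=1$, give every edge the same color).

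The main theorem of Ghaffari and Su [GS17, Theorems 1.1 and 3.1] is that a $(2+\varepsilon)\Delta$-edge-coloring can be computed deterministically in $O(\varepsilon^{-3}\log^{11}n)$ rounds. We prove a stronger statement.

**Theorem 1.** *There is a deterministic LOCAL algorithm that computes a proper edge coloring with*
$$q=\lceil(2+\varepsilon)(\Delta-1)\rceil$$
*colors in $O(\varepsilon^{-2}\log N)$ rounds. It needs the identifiers to be distinct only for vertices at distance at most two.*

Since $q<2\Delta-1+\varepsilon\Delta$ and $\log N=O(\log n)$, this implies their theorem for all $\Delta$ and $\varepsilon$. In particular, $\varepsilon=1/\log n$ gives $(2\Delta-1)(1+o(1))$ colors in $O(\log^3n)$ rounds.

### Previous results

The table lists deterministic LOCAL algorithms, with $\varepsilon$ fixed. Here $\tilde O(x)$ means $x\cdot\operatorname{polylog}x$.

| Source | Colors | Rounds |
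|---|---|---|
| Ghaffari, Su [GS17] | $(2+\varepsilon)\Delta$ | $O(\log^{11}n)$ |
| Ghaffari, Hirvonen, Kuhn, Maus, Suomela, Uitto [GHK+17] | $(2+\varepsilon)\Delta$ | $\tilde O(\log^2\Delta)\cdot\log n$ |
| Fischer, Ghaffari, Kuhn [FGK17] | $2\Delta-1$ | $\operatorname{polylog}n$ |
| Harris [Har19] | $2\Delta-1$ | $\tilde O(\log^2\Delta\log n)$ |
| Rozhoň, Ghaffari [RG20] | $2\Delta-1$ | $O(\log^7n)$ |
| Ghaffari, Kuhn [GK21] | $2\Delta-1$ | $O(\log^2\Delta\log n)$ |
| Balliu, Brandt, Kuhn, Olivetti [BBKO22] | $2\Delta-1$ | $O(\log^{12}\Delta+\log^*n)$ |
| Ghaffari, Grunau [GG24] | $2\Delta-1$ | $\tilde O(\log^{5/3}n)$ |
| Maus, Nolin, Schager [MNS26] | $(3/2+\varepsilon)\Delta$ | $O(\log^2\Delta\log n)$ |
| **Theorem 1** | $(2+\varepsilon)\Delta$ | $O(\log n)$ |
| **Corollary 3** | $(2+\varepsilon)\Delta$ | $O(\log\Delta+\log^*n)$ |

See [BMV26, CD26] for other recent results with fewer than $2\Delta-1$ colors.

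The simplest earlier proofs of the Ghaffari–Su theorem that I know follow three routes.

* **Degree splitting** [GHK+17]. Compute sinkless orientations, and use them to contract edges repeatedly into a decomposition into short paths. Derive a degree splitting and apply it recursively, controlling the accumulated error. Finish with an edge-coloring algorithm for small degrees.
* **Rounding** [GK21]. Compute weighted defective colorings, and use them to round a fractional coloring in $O(\log\Delta)$ stages. Extract a proper partial coloring with a bounded-degree independent set algorithm, and repeat.
* **Network decomposition** [RG20]. Grow clusters one identifier bit at a time, controlling their separation, their diameter and the number of discarded vertices. Repeat on the discarded vertices, and then color cluster by cluster.

### What is new

Each of these proofs first solves a different distributed problem. The proof below solves no auxiliary problem. It uses one palette, never changes a color, and maintains one invariant: a bound on the outdegree of the uncolored edges. Its only lemma concerns the edges at a single vertex and is proved from Markov's inequality and a union bound. Sections 2 and 3 contain the whole proof and use no cited result.

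The new idea is the rule for redirecting edges. If all candidate colors of an edge $uv$ are taken, then at least half are taken at $u$ or at least half are taken at $v$. We direct the edge away from such an endpoint. A vertex uses noticeably *less* than half of the palette, so if the candidates are well spread, few edges are directed away from it. In the next phase it has fewer outgoing edges and can offer each of them a larger share of the palette.

To my knowledge, both running times also improve on all previous deterministic bounds for general graphs, even for $O(\Delta)$ colors.

### Ideas used from earlier work

Letting a vertex color its incoming edges greedily comes from Panconesi and Rizzi [PR01]. Random proposals to neighbors are familiar from matching algorithms such as [II86]. Trying more colors as competition decreases is the multi-trial idea of Schneider and Wattenhofer [SW10].

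Fixing a random set system indexed by identifiers goes back to Linial [Lin92]. Fuchs and Kuhn [FK26] recently combined a fixed hash family with degree halving for vertex coloring. Lemma 2 adapts the standard existence proof for averaging samplers (see [Zuc97]). Related objects appear in randomized distributed coloring [HN21] and in streaming edge coloring [GSt23].

## 2. The algorithm

### Tables

The algorithm has one phase for each $a=\Delta,\lfloor\Delta/2\rfloor,\lfloor\Delta/4\rfloor,\dots,1$. At the start of phase $a$, the uncolored edges will be directed so that every outdegree is at most $a$. The phase has
$$T_a=\left\lceil\frac{5000}{\varepsilon^2}\Big(1+\frac{4a\ln N}{q}\Big)\right\rceil$$
steps. We refer to vertices by their identifiers.

A **slot** is a pair $s=(t,c)$ of a step $t\in[T_a]$ and a color $c\in[q]$. A **table** assigns a number $h(u,s)\in[2a]$ to each identifier $u\in[N]$ and each slot $s$. Informally, $h(u,s)=i\le a$ means that in step $t$ the vertex $u$ reserves color $c$ for its $i$th outgoing edge. A value $h(u,s)>a$ means that it reserves $c$ for its incoming edges.

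An **arc** is a triple $(u,v,i)$ with distinct $u,v\in[N]$ and $i\in[a]$. It represents an edge from $u$ to $v$ with number $i$. The **slots of the arc** are those $s$ for which
$$h(u,s)=i\quad\text{and}\quad h(v,s)>a. \tag{1}$$
A set $U\subseteq[q]$ **blocks** an arc if at least half of the arc's slots have their color in $U$. In particular, every set blocks an arc that has no slots.

A **star** is a set of arcs with a common end $w$, such that their other ends are distinct and the arcs leaving $w$ have distinct numbers.

**Lemma 2.** *For each $a\in[\Delta]$ there is a table for which no set of at most $\Delta-1$ colors blocks more than $a/2$ arcs of any star.*

We prove this in Section 3. The property can be checked by a finite search and does not involve the input graph. All vertices use the lexicographically first such table in phase $a$, and they find it without communication.

### Description

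Let $U_v$ denote the set of colors currently on the edges at $v$. Initially all edges are uncolored, and each is directed from its smaller identifier to its larger one.

> **For** $a=\Delta,\lfloor\Delta/2\rfloor,\lfloor\Delta/4\rfloor,\dots,1$:
>
> 1. **Number.** Each vertex gives its uncolored outgoing edges distinct numbers from $[a]$. Each uncolored edge is now an arc, and its slots are fixed for this phase.
>
> 2. **Color.** In step $t=1,\dots,T_a$, each vertex $v$ goes through its uncolored incoming edges $uv$ one at a time. If possible, it gives $uv$ the least color $c$ such that
>    * $(t,c)$ is a slot of $uv$,
>    * $c$ was not in $U_u\cup U_v$ at the start of the step, and
>    * $v$ has not already assigned $c$ in this step.
>
> 3. **Redirect.** An uncolored edge from $u$ to $v$ keeps its direction if $U_u$ blocks it. Otherwise it is reversed.

### Proof of Theorem 1

**The coloring is proper.** Adjacent edges colored in different steps get different colors by the second condition. Suppose that two edges at a vertex $w$ get the same color $c$ in the same step $t$. Then $s=(t,c)$ is a slot of both.

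* They cannot both enter $w$, by the third condition.
* They cannot both leave $w$, since by (1) both would have the number $h(w,s)$.
* If one leaves and one enters, then (1) gives both $h(w,s)\le a$ and $h(w,s)>a$, which is impossible.

**The outdegree bound halves.** Suppose all outdegrees of uncolored edges are at most $a$ at the start of phase $a$. This holds for $a=\Delta$.

Consider an edge from $u$ to $v$ that is still uncolored after the last step. Each of its slots $(t,c)$ was rejected in step $t$, and colors are never removed. So the color of every one of its slots now lies in $U_u\cup U_v$, and therefore $U_u$ or $U_v$ blocks the edge. Consequently, after redirection, every uncolored edge leaving a vertex $w$ is blocked by $U_w$.

If $w$ has an uncolored edge, then $|U_w|\le\Delta-1$. The uncolored edges at $w$, as directed and numbered at the start of the phase, form a star. By Lemma 2, $U_w$ blocks at most $\lfloor a/2\rfloor$ of them. Thus all outdegrees are at most $\lfloor a/2\rfloor$ at the end of the phase. After phase $a=1$ they are zero, so every edge is colored.

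**Running time.** A step takes two rounds: one to exchange the sets $U_v$ and one to announce the new colors. Numbering and redirecting take $O(1)$ rounds per phase. There are $\lfloor\log_2\Delta\rfloor+1$ phases, and their values of $a$ sum to at most $2\Delta\le2q$. Since $\Delta<N$, the number of rounds is
$$O\Big(\sum_aT_a\Big)=O\big(\varepsilon^{-2}(\log\Delta+\log N)\big)=O(\varepsilon^{-2}\log N).\qquad\blacksquare$$

## 3. Proof of Lemma 2

Choose all entries of $h$ independently and uniformly from $[2a]$. Write $T=T_a$ and $k=\lfloor a/2\rfloor+1$, so that $a/2<k\le a$. A subset of a star is a star. It therefore suffices to show that, with positive probability, no set of at most $\Delta-1$ colors blocks all arcs of a star with $k$ arcs.

Fix such a set $U$ and such a star, with center $w$. Since $|U|\le q/(2+\varepsilon)$, we have
$$q-2|U|\ge\varepsilon q/3. \tag{2}$$

Let $Y_s$ be the number of arcs of the star that have $s$ as a slot. It depends only on the entries $h(\cdot,s)$, so the variables $Y_s$ are independent. By (1), each has mean
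$$\mu=k\cdot\frac1{2a}\cdot\frac12\ge\frac18 .$$

We also have $\mathbb E\,e^{Y_s}\le e$, as conditioning on $h(w,s)$ shows:

* If $h(w,s)\le a$, then no entering arc and at most one leaving arc has the slot $s$. So $Y_s\le1$.
* If $h(w,s)>a$, then only entering arcs can have the slot $s$. Their tails are distinct, so each has it independently with probability $1/(2a)$. The conditional mean of $e^{Y_s}$ is at most $\big(1+\frac{e-1}{2a}\big)^a\le e$.

For $|\theta|\le1$ and $y\ge0$, the power series gives $e^{\theta y}\le1+\theta y+\theta^2(e^y-1)$. Hence
$$\mathbb E\,e^{\theta Y_s}\le1+\theta\mu+2\theta^2\le\exp(\theta\mu+2\theta^2). \tag{3}$$

If $U$ blocks every arc of the star, then summing over the arcs gives
$$X:=\sum_{t=1}^{T}\Big(\sum_{c\in U}Y_{(t,c)}-\sum_{c\notin U}Y_{(t,c)}\Big)\ge0 .$$
Put $\lambda=\varepsilon/96$. Markov's inequality, independence, (3) with $\theta=\pm\lambda$, and (2) give
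$$
\begin{aligned}
\Pr[X\ge0]\le\mathbb E\,e^{\lambda X}
&\le\exp\big(-\lambda\mu T(q-2|U|)+2\lambda^2Tq\big)\\
&\le\exp\big(-Tq\,(\lambda\varepsilon/24-2\lambda^2)\big)\\
&=\exp(-Tq\,\varepsilon^2/4608)\;\le\;e^{-q}N^{-4a}.
\end{aligned}
$$

There are at most $2^q$ sets $U$. A star is specified by its center and, for each arc, a direction, a number and the other end. Since $2\le N$ and $k\le a\le N$, there are at most $N(2aN)^k\le N^{4a}$ stars with $k$ arcs. By the union bound, the table fails with probability at most $(2/e)^q<1$. $\blacksquare$

The union bound covers every star and every set $U$. The lemma therefore applies to the stars and sets that arise during the algorithm, even though these depend on the table.

## 4. Dependence on the degree

Theorem 1 needs only locally distinct identifiers, so we may first shrink their range. We use Linial's theorem [Lin92]: *a graph of maximum degree at most $D$ with distinct $O(\log n)$-bit identifiers can be properly vertex-colored with $O(D^2)$ colors in $O(\log^*n)$ deterministic LOCAL rounds.*

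**Corollary 3.** *A $(2+\varepsilon)\Delta$-edge-coloring can be computed deterministically in $O(\varepsilon^{-2}\log\Delta+\log^*n)$ LOCAL rounds.*

*Proof.* Apply Linial's theorem to the square of the network, in which vertices at distance at most two are adjacent. It has maximum degree at most $\Delta^2$, and one of its rounds can be simulated in two. Use the resulting colors as identifiers in Theorem 1, with $N=O(\Delta^4)$. $\blacksquare$

## 5. Scope

The algorithm is deterministic and correct on every input. Probability is used only to show that the tables exist. They depend only on $N$, $\Delta$ and $\varepsilon$, and are found by exhaustive local search, which the LOCAL model permits (as in [FK26]). I do not give an efficient construction of them. Given the tables, all remaining computation takes polynomial time.

The argument needs the slack in (2), so it does not recover the later polylogarithmic-time results for exactly $2\Delta-1$ colors. It also does not address the separate degree-splitting and orientation results of [GS17].
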